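\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cb}{\mathcal{C}}
\newcommand{\Dt}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Bq}{\mathcal{B}}
\newcommand{\Wt}{\mathcal{W}}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}

\title[KP-II web solitons for water waves]{Justification of KP-II web solitons and of Miles' reflection law for three-dimensional water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gravity waves on water of finite depth are studied in the Kadomtsev--Petviashvili (KP-II) regime, with no assumption of decay or periodicity. We prove that every solution of the KP-II equation whose potential is bounded with all its derivatives is followed, uniformly in space, by an exact solution of the water wave problem. This holds on the full KP time scale and for logarithmically longer times. For waves of amplitude $\eps^2$, the relative error on the KP time scale is $\mathcal{O}(\eps^{1/2})$ in general and $\mathcal{O}(\eps^{3/2})$ for all web solitons. As a consequence, the Euler equations have solutions which obey the laws predicted by Miles in 1977 for the regular and Mach reflection of a solitary wave, with a run-up arbitrarily close to four times the incident height. The proof relies on energy estimates localized to the region which a signal can cross during the KP time. The solution is large in the localized norms, but the error is small.
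\end{abstract}

\maketitle

\section{Introduction}

Long waves of small amplitude on shallow water are described by the Korteweg--de Vries (KdV) equation if they are planar, and by the Kadomtsev--Petviashvili (KP-II) equation if they vary slowly along their crests. The KdV approximation was justified for the water wave problem in \cite{Craig,SW2}. The KP-II approximation was first justified for model systems \cite{GS,LS}, and then for water waves by B. Alvarez-Samaniego and D. Lannes \cite{AL}, see also \cite{Lbook}. Their theorem gives an error $o(1)$ for solutions in Sobolev spaces $H^s(\R^2)$ which satisfy zero-mass constraints. For Fermi--Pasta--Ulam (FPU) lattices, error bounds were obtained in Sobolev spaces by N. Hristov and D. E. Pelinovsky \cite{HP} and in \cite{PS}, and in the periodic setting in \cite{GP}.

The solutions of the KP-II equation which are compared with observations do not decay. They are periodic or quasi-periodic finite-gap solutions \cite{Krichever,HSS} and, above all, web solitons. The latter are networks of infinitely long crests, which are classified by totally nonnegative matrices \cite{CK,KW,Kodama} and are seen as X- and Y-shaped waves on flat beaches \cite{AB}.

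The best known prediction based on such patterns is due to J. W. Miles \cite{Miles1,Miles2}. Let a solitary wave of small height $a_0$ meet a vertical wall at the glancing angle $\kappa\sqrt{3a_0}$. According to his formal theory, the reflection is regular if $\kappa>1$, a growing Mach stem appears if $\kappa<1$, and the run-up at the wall is $\alpha(\kappa)a_0$, where
\begin{equation}\label{miles}
\alpha(\kappa)=(1+\kappa)^2 \quad (\kappa<1),\qquad
\alpha(\kappa)=\frac{4}{1+\sqrt{1-\kappa^{-2}}}\quad (\kappa>1).
\end{equation}
The fourfold amplification near $\kappa=1$ was not reached in the experiments \cite{Melville,LYK} or in the computations \cite{Tanaka}. It was approached numerically in \cite{KY}.

As far as we know, none of these predictions has been derived rigorously from the Euler equations. Existence on the required time scale is known for data in Sobolev spaces (see \cite{AL} and the recent work \cite{FM}). Non-decaying data are covered by the Cauchy theory of \cite{ABZ2}, but only locally in time. Truncating the crests far away does not reduce the problem to \cite{AL}, because the truncated wave has a large norm and no longer solves the KP-II equation.

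{\em We prove here that the KP-II approximation of water waves is valid for bounded solutions without any decay, including all web solitons, and that the reflection patterns of Miles are realized by exact solutions of the Euler equations.}

Let the depth and the gravity be equal to one. We obtain $(t,x,y)$ by multiplying the physical time and horizontal coordinates by $(\eps,\eps,\eps^2)$, where $\eps>0$ is small. Throughout the paper,
\[
\nabla:=(\partial_x,\eps\partial_y),\qquad \Delta:=\nabla\cdot\nabla .
\]
The free surface is $z=\eps^2\zeta$, the velocity potential is $\eps\Phi$, and $\psi$ is the trace of $\Phi$ on the surface. Thus $\Phi$ is the bounded solution of $\eps^2\Delta\Phi+\partial_z^2\Phi=0$ in $-1<z<\eps^2\zeta$ with trace $\psi$ and with $\partial_z\Phi=0$ at $z=-1$. The Dirichlet--Neumann operator is
\[
\G\psi=\G[\zeta]\psi:=\left(\eps^{-2}\partial_z\Phi-\eps^2\nabla\zeta\cdot\nabla\Phi\right)\big|_{z=\eps^2\zeta}.
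\]
The irrotational Euler equations for $U=(\zeta,\psi)$ take the form \cite{Lbook}
\begin{equation}\label{WW}
\left\{\begin{array}{l}
\partial_t\zeta=F(U):=\G\psi,\\[1mm]
\partial_t\psi=K(U):=-\zeta-\frac12\eps^2|\nabla\psi|^2+\frac12\eps^4(1+\eps^6|\nabla\zeta|^2)B^2,
\end{array}\right.
\end{equation}
where the rescaled vertical and horizontal velocities at the surface are
\[
B:=\frac{\G\psi+\eps^2\nabla\zeta\cdot\nabla\psi}{1+\eps^6|\nabla\zeta|^2},\qquad V:=\nabla\psi-\eps^4B\nabla\zeta .
\]
We look for $\psi\approx X(\xi,y,\tau)$ and $\zeta\approx A(\xi,y,\tau)$ with $\xi=x-t$, $\tau=\eps^2t$, and $A:=\partial_\xi X$. The function $X$ solves the KP-II equation in the potential form
\begin{equation}\label{KP}
2\partial_\xi\partial_\tau X+3(\partial_\xi X)(\partial_\xi^2X)+\tfrac13\partial_\xi^4X+\partial_y^2X=0 .
\end{equation}
The first theorem is our main approximation result.

\begin{theorem}\label{thm1}
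Let $k\in\mathbb{N}$ and $0<T\le\infty$. Let $X$ be a solution of \eqref{KP} for $(\xi,y)\in\R^2$ and $0\le\tau\le T$ which is bounded together with each of its derivatives. There exist $C,c,\eps_0>0$ such that for $\eps\in(0,\eps_0)$ the system \eqref{WW} with $(\zeta,\psi)|_{t=0}=(A,X)|_{\tau=0}$ has a unique smooth solution with bounded derivatives for
\begin{equation}\label{times}
0\le \tau=\eps^2t\le\min\{T,c|\log\eps|\},
\end{equation}
and this solution satisfies
\begin{equation}\label{result}
\|\zeta-A\|_{W^{k,\infty}(\R^2)}+\|\nabla(\psi-X)\|_{W^{k,\infty}(\R^2)}\le C\eps^{\nu}e^{C\tau}
\end{equation}
with $\nu=\frac12$. One can take $\nu=\frac32$ if, in addition,
\begin{equation}\label{crest}
\sup_{y,\tau}\int_\R|\partial^\beta_{\xi,y,\tau}X|^2\,d\xi<\infty\qquad\text{for every }|\beta|\ge1 .
\end{equation}
\end{theorem}

\begin{remark}
Theorem \ref{thm1} applies with $T=\infty$ to the real nonsingular finite-gap solutions $A=\frac43\partial_\xi^2\log\vartheta$ of any genus, where $\vartheta$ is a positive theta function of linear phases. Indeed, for $X=\frac43\partial_\xi\log\vartheta$ the left-hand side of \eqref{KP} is independent of $\xi$ by the KP-II equation for $A$. It is also the $\xi$-derivative of a bounded function, so it vanishes.
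\end{remark}

\begin{remark}\label{rem-idea}
We adopt the scheme of \cite{HP}, which goes back to \cite{SW1}. The equations are written for derivatives of the potential, the ansatz is corrected by near-identity terms, and the error is measured by an energy with cubic terms. The residual contains the nonlocal term $\partial_\xi^{-1}\partial_\tau^2A=\partial_\tau^2X$, whose control is the main difficulty in \cite{HP}. This term is bounded for web solitons, but neither it nor $A$ is square integrable.

The new ingredient is the following count. During the time $\eps^{-2}$, a signal crosses a rectangle of size $\eps^{-2}\times\eps^{-1}$. On this rectangle, the $L^2$ norm of a bounded function is $\mathcal{O}(\eps^{-3/2})$, and that of a web soliton is $\mathcal{O}(\eps^{-1/2})$. The residual accumulates to the relative size $\eps^2$, which beats both losses. To use this, we need estimates for \eqref{WW} which are linear in the large localized norm, with constants depending only on supremum norms. Uniformly local and weighted norms are classical tools \cite{Kato,MS,ABZ2}, and logarithmic time intervals were used for FPU chains in \cite{KhP}.
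\end{remark}

Next we recall the web solitons. Let $k_1<\dots<k_m$, and let $\Delta_I\geq 0$ be the maximal minors of a matrix of full row rank with $m$ columns. It is well known \cite{CK,Kodama} that \eqref{KP} is solved by
\begin{equation}\label{web}
X=\tfrac43\partial_\xi\log\Theta,\qquad
\Theta=\sum_I\Delta_I\prod_{\substack{i,j\in I\\ i<j}}(k_j-k_i)\prod_{i\in I}e^{k_i\xi+k_i^2y-\frac23k_i^3\tau}.
\end{equation}

\begin{theorem}\label{thm2}
{\rm (a)} For every web soliton \eqref{web}, Theorem \ref{thm1} holds with $T=\infty$ and $\nu=\frac32$.

{\rm (b)} Let $\kappa>0$, $\kappa\ne1$. There are constants $C,c,b,\eps_0>0$ and a web soliton $A$ with the following properties. As $y\to+\infty$, $A$ splits into an incident line soliton of height $1$, with the crest parallel to $\xi=\sqrt3\kappa y$, and a reflected one of height $\min\{\kappa^2,1\}$. For $\eps\in(0,\eps_0)$, the water wave problem in $y>0$ with a vertical wall at $y=0$ has a smooth solution for $0\le\tau\le c|\log\eps|$ such that $|\zeta-A|\le C\eps$ and
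\begin{equation}\label{runup}
\Big|\sup_{x\in\R}\zeta(t,x,0)-\alpha(\kappa)\Big|\le C(\eps+e^{-b\tau}).
\end{equation}
If $\kappa<1$, this solution has a Mach stem of length $y_*=(1-\kappa)\tau/\sqrt3$: for some $\xi_0\in\R$ and all $0\le y\le y_*$,
\begin{multline}\label{stem}
\Big|\zeta-(1+\kappa)^2\sech^2\Big(\tfrac{\sqrt3}{2}(1+\kappa)\big(\xi-\xi_0-\tfrac12(1+\kappa)^2\tau\big)\Big)\Big|\\
\le C\big(\eps+e^{-3\kappa(y_*-y)}\big).
\end{multline}
\end{theorem}

\begin{remark}
In physical variables, the incident wave has the height $a_0=\eps^2$ and the glancing angle $\arctan(\kappa\sqrt{3a_0})$, and the stem grows at the rate $(1-\kappa)\sqrt{a_0/3}$. These are the values of Miles. At $\tau=c|\log\eps|$, the right-hand side of \eqref{runup} is a positive power of $\eps$. Since $\alpha(\kappa)\to4$ as $\kappa\to1$, every amplification factor below $4$ is exceeded by some exact water wave. Our initial data are those of the reflection pattern itself. We do not prove that this pattern attracts the solution generated by an incident wave alone.
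\end{remark}

The paper has the following structure. Section \ref{sec2} contains weighted estimates for the Dirichlet--Neumann operator and for solutions of \eqref{WW}, and a local existence result. Theorem \ref{thm1} is proven in four steps in Section \ref{sec3}, and Theorem \ref{thm2} is proven in Section \ref{sec4}. Section \ref{sec5} lists some open questions.

\section{Preliminary results}\label{sec2}

Let $\Cb$ be the space of functions on $\R^2$ which are bounded with all derivatives. We write $|f|_s$ for the $W^{s,\infty}$ norm and $\partial^\beta$ for the ordinary derivatives in $(x,y)$. The Rayleigh--Taylor coefficient is
\[
a:=1+\eps^4(\partial_tB+\eps^2V\cdot\nabla B),
\]
where the time derivative is computed from \eqref{WW}. We use the following known facts.

\begin{proposition}\label{known}
Fix $\eps>0$, and consider solutions of \eqref{WW} with $\inf(1+\eps^2\zeta)>0$ and $\inf a>0$.

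{\rm (i)} \cite{ABZ1}, \cite[Theorem 1.2]{dP} Initial data in $H^\infty(\R^2)^2$ with these properties give a unique maximal solution in $C([0,t_*),H^\infty(\R^2)^2)$. If $t_*<\infty$, then one of $1/\inf(1+\eps^2\zeta)$, $1/\inf a$, and $|(\zeta,V,B)|_2+|a|_1+|\partial_ta|_0$ is unbounded on $[0,t_*)$.

{\rm (ii)} \cite{ABZ2} A solution in $C([0,t_1],\Cb^2)$ is determined by its initial data.

{\rm (iii)} \cite{L05}, \cite[Chapter 3]{Lbook} The derivative of $\G[\zeta]\psi$ with respect to $\zeta$ in the direction $\eta$ is $-\eps^4\G(B\eta)-\eps^2\nabla\cdot(V\eta)$.
\end{proposition}

The identity in (iii) is obtained by differentiating the boundary value problem for $\Phi$. It does not use decay and holds in $\Cb$.

Let $\Wt_1$ and $\Wt_\eps$ be the families of all translates of the weights
\[
\exp\big(-\sqrt{1+x^2+y^2}\big)\qquad\text{and}\qquad \exp\big(-\sqrt{1+\eps^4x^2+\eps^2y^2}\big),
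\]
respectively. Set $\lambda=1$ for $w\in\Wt_1$ and $\lambda=\eps^2$ for $w\in\Wt_\eps$. Then
\begin{equation}\label{weight}
|\partial^\beta w|\lesssim w,\qquad|\nabla^jw|\lesssim\lambda w\quad(j\ge1).
\end{equation}
Here and below, constants are independent of $\eps$ and $w$. For functions on $\R^2$ or on the strip $S=\R^2\times(-1,0)$ we put
\[
\|f\|_{s,w}:=\sum_{|\beta|\le s}\|w\,\partial^\beta f\|_{L^2}.
\]
For $U=(\zeta,\psi)$, the symbols $|U|_s$ and $\|U\|_{s,w}$ denote the corresponding norms of $(\zeta,\nabla\psi)$. By \eqref{weight} and integration by parts, the norms $\|\cdot\|_{s,w}$ obey the usual interpolation inequalities. Sobolev's embedding gives
\begin{equation}\label{sob}
|f|_s\lesssim\sup_{w\in\Wt_1}\|f\|_{s+2,w}\lesssim\min\Big\{|f|_{s+2},\ \sup_{w\in\Wt_\eps}\|f\|_{s+2,w}\Big\}.
\end{equation}

We map $S$ onto the fluid domain by $z\mapsto z+\eps^2(1+z)\zeta$. With $D:=(\nabla,\eps^{-1}\partial_z)$, the harmonic extension $\Phi$ of $f\in\Cb$ becomes the bounded solution of
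\[
D\cdot(MD\Phi)=0,\qquad\Phi|_{z=0}=f,\qquad(MD\Phi)_3|_{z=-1}=0,
\]
where
\[
M=\begin{pmatrix}(1+\eps^2\zeta)I&-\eps^3(1+z)\nabla\zeta\\[1mm] -\eps^3(1+z)\nabla\zeta^T&\dfrac{1+\eps^6(1+z)^2|\nabla\zeta|^2}{1+\eps^2\zeta}\end{pmatrix}.
\]
By Schauder theory, $\Phi$ has bounded derivatives and depends smoothly on $\zeta$. If the subscript $h$ denotes the two horizontal components, then
\begin{gather}
\G f=\eps^{-1}(MD\Phi)_3\big|_{z=0}=-\nabla\cdot\int_{-1}^0(MD\Phi)_h\,dz,\label{Gform}\\
\int_SMD\Phi\cdot D\Psi=\int_{\R^2}(\G f)\,\Psi|_{z=0}\label{green}
\end{gather}
for every exponentially decaying $\Psi$. Let $E_0f$ be the harmonic extension for $\zeta=0$, which commutes with $\partial^\beta$, and set
\[
[f]_{s,w}:=\|DE_0f\|_{s,w},\qquad\|f\|_{*}:=\|f\|_{0,w}+[f]_{0,w}.
\]
We write $\delta^j$ for the $j$-th variation with respect to $\zeta$ in directions $\zeta_1,\dots,\zeta_j$. The first lemma gives weighted versions of estimates which are known in Sobolev spaces \cite{Lbook}.

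\begin{lemma}\label{DN}
Let $\eps$ be small, $\eps|\zeta|_2\le1$, $w\in\Wt_1\cup\Wt_\eps$, and $s,j\ge0$. Then
\begin{gather}
\|D\Phi\|_{s,w}\sim[f]_{s,w}\lesssim\|\nabla f\|_{s,w}\lesssim[f]_{s+1,w},\qquad\|qf\|_*\lesssim|q|_1\|f\|_*,\label{G0}\\
\|(\delta^j\G)f\|_{s,w}\lesssim\eps^{2j}[f]_{s+1,w},\qquad\|(\delta^j\G)f\|_*\lesssim\eps^{2j-1}[f]_{1,w},\label{G1}\\
\|\G f\|_{0,w}\lesssim\eps^{-1}\|\nabla f\|_{0,w},\qquad\|\Phi\|_{0,w}\lesssim\|f\|_{0,w},\label{G2}\\
\big\|\G f+\Delta f+\tfrac13\eps^2\Delta^2f+\eps^2\nabla\cdot(\zeta\nabla f)\big\|_{s,w}\lesssim\eps^4\|\nabla f\|_{s+5,w}.\label{G3}
\end{gather}
The constants depend on $|\zeta|_{s+2}$ and $|\zeta_i|_{s+2}$ in \eqref{G0}--\eqref{G2}, and on $|\zeta|_{s+4}$ in \eqref{G3}.
\end{lemma}

\begin{proof}
Let $\Psi$ have bounded derivatives and vanish at $z=0$. Suppose that
\begin{equation}\label{weak}
\int_S(MD\Psi+H)\cdot D\chi=0
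\end{equation}
for all decaying $\chi$ which vanish at $z=0$. We claim that
\begin{equation}\label{ell}
\eps^{-1}\|\Psi\|_{s,w}\le\|D\Psi\|_{s,w}\lesssim\|H\|_{s,w}.
\end{equation}
The first bound is Poincar\'e's inequality in $z$. For the second one with $s=0$, take $\chi=w^2\Psi$. We have $M=I+\mathcal{O}(\eps)$, and the term with $\nabla w$ carries a factor $\eps$ by the first bound, so it can be absorbed. The case $s>0$ follows by applying $\partial^\beta$ to \eqref{weak} and by induction.

If $\tilde f$ is any extension of $f$ to $S$, then \eqref{ell} for $\Phi-\tilde f$ gives $\|D\Phi\|_{s,w}\lesssim\|D\tilde f\|_{s,w}$. The same holds for $E_0f$ in place of $\Phi$. This proves the equivalence in \eqref{G0} and shows that
\begin{equation}\label{ext}
[f]_{s,w}\lesssim\|D\tilde f\|_{s,w}\qquad\text{for every extension }\tilde f .
\end{equation}
The remaining bounds in \eqref{G0} follow from the extensions $f$ of $f$ and $qE_0f$ of $qf$, and from Poincar\'e's inequality for $\nabla(E_0f-f)$ and $E_0f-f$.

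We have $\delta^jM=\mathcal{O}(\eps^{2j})$. For $j\ge1$, the function $\delta^j\Phi$ vanishes at $z=0$ and solves \eqref{weak} with $H=\delta^j(MD\Phi)-MD\delta^j\Phi$. Induction on $j$ yields
\[
\|\delta^j(MD\Phi)\|_{s+1,w}\lesssim\eps^{2j}[f]_{s+1,w},
\]
and the first bound in \eqref{G1} follows from \eqref{Gform}. The second one follows from \eqref{ext} with the extension $\eps^{-1}\delta^j(MD\Phi)_3$, because $D_3(MD\Phi)_3=-\nabla\cdot(MD\Phi)_h$.

For the first bound in \eqref{G2}, we use Rellich's identity with $\rho=(1+z)w^2$:
\begin{multline*}
D\cdot\big[2\rho(D_3\Phi)MD\Phi-\rho(MD\Phi\cdot D\Phi)e_3\big]\\
=2(MD\Phi\cdot D\rho)D_3\Phi-D_3(\rho M)D\Phi\cdot D\Phi .
\end{multline*}
Since $|D\rho|\lesssim\eps^{-1}w^2$, integration over $S$ gives
\[
\int_{z=0}w^2\big(M_{33}(D_3\Phi)^2-(1+\eps^2\zeta)|\nabla f|^2\big)\lesssim\|D\Phi\|_{0,w}^2\lesssim\|\nabla f\|_{0,w}^2,
\]
and we conclude by \eqref{Gform}. For the second bound, let $\rho=(1-(1+z)^2)w^2$ instead. Then $D\cdot(MD\rho)\le-\eps^{-2}w^2$ for small $\eps$, and $(MD\rho)_3=0$ at $z=-1$. Since $D\cdot(MD(\Phi^2))\ge0$, Green's formula for $\rho$ and $\Phi^2$ gives
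\[
\eps^{-2}\int_Sw^2\Phi^2\le2\eps^{-2}\int_{z=0}M_{33}w^2f^2 .
\]

Finally, let $\Phi_0=f+\frac12\eps^2(1-(1+z)^2)\Delta f$. We have $(MD\Phi_0)_3=0$ at $z=-1$. The terms of order one in $R_0:=D\cdot(MD\Phi_0)$ cancel, so that $\|R_0\|_{s+2,w}\lesssim\eps^2\|\nabla f\|_{s+5,w}$. The function $\Psi=\Phi-\Phi_0$ solves \eqref{weak} with $H=\eps e_3\int_{-1}^zR_0\,dz$. By \eqref{ell}, $D\Psi=\mathcal{O}(\eps^3)$ and $\Psi=\mathcal{O}(\eps^4)$ in the norm $\|\cdot\|_{s+2,w}$. Hence $(MD\Psi)_h=\mathcal{O}(\eps^4)$ in the norm $\|\cdot\|_{s+1,w}$. Moreover,
\[
\int_{-1}^0(MD\Phi_0)_h\,dz=(1+\eps^2\zeta)\nabla f+\tfrac13\eps^2\nabla\Delta f+\mathcal{O}(\eps^4).
\]
All remainders are linear in $\nabla f$, and \eqref{G3} follows from \eqref{Gform}.
\end{proof}

Lemma \ref{DN} with $w\in\Wt_1$ and \eqref{sob} give bounds in supremum norms. The norms $|\cdot|_s$ of $B$, $V$, and of their variations with respect to $U$ are bounded in terms of the norms $|\cdot|_{s+4}$ of $U$ and of the directions of variation. By using \eqref{WW} once and twice, we obtain
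\begin{equation}\label{coef}
|\partial_tU|_s\le C(|U|_{s+5}),\qquad|a-1|_1+|\partial_ta|_0\le\eps^4C(|U|_{14}).
\end{equation}

We now localize the energy of \cite{L05,Lbook}, which is based on Alinhac's good unknown. Let
\[
\eta_\gamma:=\partial^\gamma\zeta,\qquad g_\gamma:=\partial^\gamma\psi-\eps^4B\,\partial^\gamma\zeta,
\]
let $\Phi_\gamma$ be the harmonic extension of $g_\gamma$, and define
\[
\E:=\sum_{1\le|\gamma|\le2n}\Big(\int_{\R^2}w^2a\,\eta_\gamma^2+\int_Sw^2MD\Phi_\gamma\cdot D\Phi_\gamma\Big),\qquad Q^2:=\E+\|U\|_{0,w}^2 .
\]
The next lemma requires no bound on $Q$.

\begin{lemma}\label{high}
For every $L>0$ there is $\eps_0>0$ such that the following holds for $\eps<\eps_0$, $n\ge8$, and $w\in\Wt_1\cup\Wt_\eps$. If $U\in C^1([0,t_1],\Cb^2)$ solves \eqref{WW} and $|U|_{14}\le L$, then
\begin{equation}\label{highest}
\|U\|_{2n-2,w}\lesssim Q\lesssim\|U\|_{2n+1,w},\qquad|\E'(t)|\lesssim\lambda Q^2,
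\end{equation}
with constants which depend only on $n$ and $|U|_{n+6}$.
\end{lemma}

\begin{proof}
{\em Equivalence of norms.} By \eqref{coef}, we may assume that Lemma \ref{DN} applies and that $\frac12\le a\le2$. Then $\|\zeta\|_{2n,w}\lesssim Q$, and $[g_\gamma]_{0,w}\lesssim Q$ for $1\le|\gamma|\le2n$. For $1\le|\beta|\le2n-1$, we use
\[
\partial^\beta\psi=g_\beta+\eps^4B\eta_\beta,\qquad\partial_ig_\beta=g_{\beta+e_i}-\eps^4(\partial_iB)\eta_\beta,
\]
together with \eqref{G0}, to get
\begin{equation}\label{sub}
[\psi]_{2n-1,w}+[g_\beta]_{1,w}\lesssim Q .
\end{equation}
The first part of \eqref{highest} now follows from \eqref{G0}.

{\em Equations for the derivatives.} Let $Y=(\eta,\phi)$ and $g=\phi-\eps^4B\eta$. Proposition \ref{known}(iii) and a direct computation give
\begin{equation}\label{lin}
\begin{split}
dF(U)Y&=\G g-\eps^2\nabla\cdot(V\eta),\\
dK(U)Y&=-\eta-\eps^2V\cdot\nabla g-\eps^6(V\cdot\nabla B)\eta+\eps^4B\,dF(U)Y .
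\end{split}
\end{equation}
We apply $\partial^\gamma$ to \eqref{WW}. Since $F$ and $K$ commute with translations, Fa\`a di Bruno's formula and \eqref{lin} yield, with $\Dt:=\partial_t+\eps^2V\cdot\nabla$,
\begin{equation}\label{quasi}
\Dt\eta_\gamma+\eps^2(\nabla\cdot V)\eta_\gamma-\G g_\gamma=r_\gamma,\qquad\Dt g_\gamma+a\eta_\gamma=s_\gamma .
\end{equation}
The pair $(r_\gamma,s_\gamma)$ is a finite sum of terms
\[
r=d^jF(U)(Y,U_2,\dots,U_j),\qquad s=d^jK(U)(Y,U_2,\dots,U_j)-\eps^4Br,
\]
where $j\ge2$ and the arguments are derivatives of $U$ of total order $|\gamma|$. We let $Y=\partial^\beta U$ be an argument of the highest order. Then $1\le|\beta|\le2n-1$, and the other arguments have order at most $n$, so their norms $|\cdot|_6$ are bounded by $|U|_{n+6}$. Let $\delta$ denote the variation in the directions $U_2,\dots,U_j$ at fixed $Y$. By \eqref{lin}, with $(\eta,g)=(\eta_\beta,g_\beta)$,
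\begin{align*}
r&=\delta(\G g)-\eps^2\nabla\cdot(\eta\,\delta V),\\
s&=-\eps^2\delta(V\cdot\nabla g)-\eps^6\eta\,\delta(V\cdot\nabla B)+\eps^4\big[\delta(B\,dF(U)Y)-Br\big].
\end{align*}
We claim that
\begin{equation}\label{rs}
\|r\|_{0,w}+\|s\|_*\lesssim\eps^2Q .
\end{equation}
All variations of $B$ and $V$ which occur are bounded in the norm $|\cdot|_2$. We also have $\|f\|_*\lesssim\|f\|_{1,w}$ and $\|\nabla f\|_*\lesssim[f]_{1,w}$ by \eqref{G0}.

Suppose that $|\beta|\le2n-2$, so that $\|\eta\|_{2,w}\lesssim Q$. Every variation of $g$ of positive order equals $-\eps^4\eta$ times a variation of $B$, hence it is $\mathcal{O}(\eps^4Q)$ in $[\cdot]_{1,w}$. In each term of $\delta(\G g)$, at least one of $\G$ and $g$ is varied. Therefore \eqref{G1} and \eqref{sub} give the bound for $r$. The same estimates show that $dF(U)Y$ and its variations are $\mathcal{O}(\eps^{-1}Q)$ in $\|\cdot\|_*$. The three terms of $s$ are thus bounded by $\eps^2Q$, $\eps^6Q$, and $\eps^3Q$.

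Suppose that $|\beta|=2n-1$, so that only $\|\eta\|_{1,w}\lesssim Q$ is available. Then $j=2$ and $U_2=\partial_iU$. The terms with $\nabla\eta$ cancel in $s$, and we find
\begin{align*}
r&=(\delta\G)g-\eps^4\G(\eta\,\partial_iB)-\eps^2\nabla\cdot(\eta\,\partial_iV),\\
s&=-\eps^2\partial_iV\cdot\nabla g+\eps^4(\partial_iB)\G g-\eps^6\big((\partial_iB)\nabla\cdot V+\partial_iV\cdot\nabla B\big)\eta .
\end{align*}
The second term of $r$ is $\mathcal{O}(\eps^3Q)$ by \eqref{G2}. All the other terms are estimated by \eqref{G0}, \eqref{G1}, and \eqref{sub}. This proves \eqref{rs}.

{\em Energy balance.} We drop the index $\gamma$. The first equation in \eqref{quasi}, integration by parts, \eqref{coef}, and \eqref{rs} give
\begin{equation}\label{bal1}
\frac{d}{dt}\int_{\R^2}w^2a\eta^2=2\int_{\R^2}w^2a\eta\,\G g+\mathcal{O}(\eps^2Q^2).
\end{equation}
Let $\Gamma:=\Dt\Phi$, whose trace is $s-a\eta$. We have $\Dt D\Phi=D\Gamma-\eps^2ND\Phi$, where $N_{il}=\nabla_iV_l$ for $i,l\le2$ and the other entries of $N$ are zero. Put
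\[
M_1:=\Dt M+\eps^2\big((\nabla\cdot V)M-MN-N^TM\big)=\mathcal{O}(\eps^2).
\]
Then
\begin{equation}\label{bal2}
\frac{d}{dt}\int_Sw^2MD\Phi\cdot D\Phi=2\int_Sw^2MD\Phi\cdot D\Gamma+\mathcal{O}(\eps^2Q^2).
\end{equation}
In the same way, differentiating the identity $\int_SMD\Phi\cdot D\chi=0$ shows that $\int_S(MD\Gamma+M_1D\Phi)\cdot D\chi=0$ whenever $\chi$ vanishes at $z=0$. By \eqref{ell}, $\Gamma$ differs from the harmonic extension of $s-a\eta$ by $\mathcal{O}(\eps^3Q)$ in $\|\cdot\|_{0,w}$. Hence $\|\Gamma\|_{0,w}\lesssim Q$ by \eqref{G2}. Formula \eqref{green} with $\Psi=w^2\Gamma$ and \eqref{weight} now give
\[
\int_Sw^2MD\Phi\cdot D\Gamma=\int_{\R^2}w^2(s-a\eta)\G g+\mathcal{O}(\lambda Q^2).
\]
Formula \eqref{green} with $\Psi=w^2E_0s$ gives $|\int w^2s\,\G g|\lesssim Q\|s\|_*\lesssim\eps^2Q^2$. The terms with $a\eta\,\G g$ cancel in the sum of \eqref{bal1} and \eqref{bal2}, and the lemma follows since $\eps^2\le\lambda$.
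\end{proof}

The last lemma of this section provides smooth non-decaying solutions on a time interval which depends on finitely many derivatives of the data.

\begin{lemma}\label{local}
For every $L>0$ there are $\eps_0,t_0>0$ such that if $\eps<\eps_0$, $U(0)\in\Cb^2$, and $|U(0)|_{31}\le L$, then \eqref{WW} has a unique solution $U\in C^1([0,t_0],\Cb^2)$.
\end{lemma}

\begin{proof}
We multiply the data by $\chi(x/\ell,y/\ell)$, where $\chi\in C_c^\infty(\R^2)$ equals one near the origin. For large $\ell$, the norm $|\cdot|_{31}$ of the new data is at most $L+1$. Let $U^\ell$ be the solution from Proposition \ref{known}(i).

Assume that $|U^\ell|_{21}\le L+2$ on $[0,t]$ with $t\le1$. We apply Lemma \ref{high} with $n=15$ and $w\in\Wt_1$. Since $\|\partial_tU^\ell\|_{0,w}\lesssim\|U^\ell\|_{2,w}\lesssim Q$ by \eqref{WW} and \eqref{G1}, Gronwall's inequality gives $Q\le C(L)$. Then $|U^\ell|_{26}\le C(L)$ by \eqref{sob}, and $|\partial_tU^\ell|_{21}\le C(L)$ by \eqref{coef}. Therefore the assumption persists up to a time $t_0(L)>0$, and $U^\ell$ exists on $[0,t_0]$ by \eqref{coef} and Proposition \ref{known}(i).

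By the same argument, a bound for $|U^\ell|_{n+6}$ on $[0,t_0]$ implies a bound for $|U^\ell|_{2n-4}$. Starting from $n=15$, we bound all derivatives uniformly in $\ell$. The potential itself is bounded by the second equation in \eqref{WW}. Along a sequence $\ell\to\infty$, the functions $U^\ell$ and the harmonic extensions of their potentials converge locally uniformly with all derivatives. The limit solves \eqref{WW}, and it is unique by Proposition \ref{known}(ii).
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We fix an integer $n\ge\max\{66,k+2\}$. In this section $w\in\Wt_\eps$, and
\[
\Lambda:=\eps^{\nu-2}\ge1 .
\]
We have $\|w\|_{L^2}\lesssim\eps^{-3/2}$ and $\int\sup_xw^2\,dy\lesssim\eps^{-1}$. In both cases of the theorem, this gives
\begin{equation}\label{size}
\|w\,\partial_{\xi,y,\tau}^\beta X\|_{L^2(\R^2)}\le C_\beta\Lambda,\qquad|\beta|\ge1,
\end{equation}
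uniformly in time and in the centre of $w$.

\subsection{Step 1. Decomposition}
We define the approximation $U_a=(\zeta_a,\psi_a)$ by $\psi_a:=X(x-t,y,\eps^2t)$ and
\begin{equation}\label{ansatz}
\zeta_a:=-\partial_t\psi_a-\tfrac12\eps^2|\nabla\psi_a|^2=A-\eps^2\big(\partial_\tau X+\tfrac12A^2\big)-\tfrac12\eps^4(\partial_yX)^2 .
\end{equation}
The role of the strain variables of \cite{HP} is played by a velocity. As in \cite{BCL}, we choose it so that the linear dispersion becomes skew-symmetric:
\[
\Sm:=1+\tfrac16\eps^2\Delta,\qquad v:=\Sm\nabla\psi,\qquad v_a:=\Sm\nabla\psi_a .
\]
For $W=(\zeta,v)$ and $W_a=(\zeta_a,v_a)$, we introduce the Boussinesq operator
\[
\Bq(W):=\begin{pmatrix}\partial_t\zeta+\Sm\nabla\cdot v+\eps^2\nabla\cdot(\zeta v)\\ \partial_tv+\Sm\nabla\zeta+\eps^2(v\cdot\nabla)v\end{pmatrix}.
\]
The error $R=(R_1,R_2):=W-W_a$ satisfies
\begin{equation}\label{error}
\begin{split}
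\partial_tR_1+\Sm\nabla\cdot R_2+\eps^2(\zeta\nabla\cdot R_2+v\cdot\nabla R_1)&=Res_1-\eps^2(R_2\cdot\nabla\zeta_a+R_1\nabla\cdot v_a),\\
\partial_tR_2+\Sm\nabla R_1+\eps^2(v\cdot\nabla)R_2&=Res_2-\eps^2(R_2\cdot\nabla)v_a,
\end{split}
\end{equation}
where $Res:=\Bq(W)-\Bq(W_a)$.

\subsection{Step 2. Residual terms}
Both the exact solution and the approximation contribute to the residual.

\begin{lemma}\label{res}
We have $|U_a|_s\lesssim1$ and $\|U_a\|_{s,w}\lesssim\Lambda$ for every $s$. If $U$ solves \eqref{WW} with $|U|_{n+6}\le L$ and $\eps$ is small, then
\[
\|Res\|_{n,w}\le C(L)\eps^4\big(\Lambda+\|U\|_{n+5,w}\big).
\]
\end{lemma}

\begin{proof}
The bounds on $U_a$ follow from \eqref{size} and \eqref{ansatz}. Since $\partial_t=-\partial_\xi+\eps^2\partial_\tau$ on functions of $(\xi,y,\tau)$, we have
\begin{align*}
\partial_t\zeta_a&=-\partial_\xi A+\eps^2(2\partial_\tau A+A\partial_\xi A)+\mathcal{O}(\eps^4),\\
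\Sm\nabla\cdot v_a&=\partial_\xi A+\eps^2\big(\partial_y^2X+\tfrac13\partial_\xi^3A\big)+\mathcal{O}(\eps^4),\\
\eps^2\nabla\cdot(\zeta_av_a)&=2\eps^2A\partial_\xi A+\mathcal{O}(\eps^4).
\end{align*}
The terms of orders $1$ and $\eps^2$ add up to zero by \eqref{KP}. With $u_a=\nabla\psi_a$, the second component of $\Bq(W_a)$ equals $\eps^2[(v_a\cdot\nabla)v_a-\Sm((u_a\cdot\nabla)u_a)]=\mathcal{O}(\eps^4)$. Each remainder is $\eps^4$ times a polynomial without constant term in the derivatives of $X$ of positive order. We bound one factor of each monomial by \eqref{size} and the others in $L^\infty$. This gives $\|\Bq(W_a)\|_{n,w}\lesssim\eps^4\Lambda$.

For the exact solution, with $u=\nabla\psi$, we obtain from \eqref{WW} that
\begin{align*}
\Bq_1(W)&=\big[\G\psi+\Delta\psi+\tfrac13\eps^2\Delta^2\psi+\eps^2\nabla\cdot(\zeta u)\big]+\tfrac1{36}\eps^4\Delta^3\psi+\tfrac16\eps^4\nabla\cdot(\zeta\Delta u),\\
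\Bq_2(W)&=\eps^2\big[(v\cdot\nabla)v-\Sm((u\cdot\nabla)u)\big]+\tfrac12\eps^4\Sm\nabla\big((1+\eps^6|\nabla\zeta|^2)B^2\big).
\end{align*}
The first bracket is estimated by \eqref{G3}. The second bracket is quadratic in $u$ and contains a factor $\eps^2$. In the last term, the factor $B$ with more derivatives is estimated by $\|B\|_{n+3,w}\lesssim\|u\|_{n+4,w}$, which follows from \eqref{G1}, and the other factors are estimated in $L^\infty$. Thus $\|\Bq(W)\|_{n,w}\le C(L)\eps^4\|U\|_{n+5,w}$.
\end{proof}

\subsection{Step 3. Energy estimates}
We measure the error by
\[
E(t):=\sum_{|\beta|\le n}\int_{\R^2}w^2\Big((\partial^\beta R_1)^2+(1+\eps^2\zeta_a+\eps^2R_1)|\partial^\beta R_2|^2\Big).
\]
As in \cite{HP}, the terms with $\zeta_a+R_1=\zeta$ are included in order to remove from $E'(t)$ the quadratic interactions which lose a derivative.

\begin{lemma}\label{growth}
If $U$ solves \eqref{WW} with $|U|_{n+6}\le L$ and $\eps$ is small, then $E\sim\|R\|_{n,w}^2$ and
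\[
|E'(t)|\le C(L)\Big(\eps^2E+\eps^4\big(\Lambda+\|U\|_{n+5,w}\big)E^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
The equivalence holds because $\eps^2|\zeta|_0\le\frac12$. We apply $\partial^\beta$ to \eqref{error} and write $(Z_1,Z_2)=\partial^\beta R$. The commutators and the right-hand sides are bounded in $\|\cdot\|_{0,w}$ by $C(L)\eps^2E^{1/2}+\|Res\|_{n,w}$. The transport terms, after integration by parts, and the term with $\partial_t\zeta$ contribute $\mathcal{O}(\eps^2E)$. The remaining contribution to $-\frac12E'(t)$ is
\[
\int w^2(1+\eps^2\zeta)\nabla\cdot(Z_1Z_2)+\frac{\eps^2}{6}\int Z_2\cdot[w^2,\Delta\nabla]Z_1+\frac{\eps^4}{6}\int w^2\zeta\,Z_2\cdot\Delta\nabla Z_1 .
\]
By \eqref{weight} with $\lambda=\eps^2$, the first term is $\mathcal{O}(\eps^2E)$ after integration by parts, and the other two are $\mathcal{O}(\eps^4\|R\|_{n+3,w}E^{1/2})$. It remains to use Lemma \ref{res} and the bound $\|R\|_{n+3,w}\lesssim\Lambda+\|U\|_{n+5,w}$.
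\end{proof}

\subsection{Step 4. Bound on the approximation error}
By \eqref{size} and \eqref{ansatz}, the initial data satisfy, for every $s$,
\begin{equation}\label{init}
\|U(0)-U_a(0)\|_{s,w}\lesssim\eps^2\Lambda=\eps^\nu,\qquad\|U(0)\|_{s,w}\lesssim\Lambda .
\end{equation}
Lemma \ref{local} gives a local solution. Consider an interval $[0,t_1]$, contained in \eqref{times}, on which the solution exists and
\begin{equation}\label{boot}
\sup_{w\in\Wt_\eps}\|U-U_a\|_{n+8,w}\le1 .
\end{equation}
By \eqref{sob}, we have $|U|_{n+6}\le L$ on $[0,t_1]$, where $L$ depends only on $X$ and $n$. We also have $\|U\|_{0,w}\lesssim\Lambda$. All constants below are independent of $t_1$ and $c$.

Lemma \ref{high} with $\lambda=\eps^2$ gives $\E'\lesssim\eps^2(\E+\Lambda^2)$. By \eqref{init} and Gronwall's inequality,
\begin{equation}\label{big}
\|U\|_{2n-2,w}\le C\Lambda e^{C\tau}.
\end{equation}
We insert this bound into Lemma \ref{growth} and use Gronwall's inequality again. After increasing $C$, we get $\|R\|_{n,w}\le C\eps^2\Lambda e^{C\tau}$. Since $\nabla(\psi-\psi_a)=R_2-\frac16\eps^2\Delta\nabla(\psi-\psi_a)$, it follows from \eqref{big} that
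\begin{equation}\label{small}
\|U-U_a\|_{n,w}\le C\eps^2\Lambda e^{C\tau}=C\eps^\nu e^{C\tau}.
\end{equation}
We interpolate between \eqref{small} and \eqref{big} with the exponent $8/(n-2)\le1/8$. Since $\Lambda\le\eps^{-3/2}$, this yields
\[
\|U-U_a\|_{n+8,w}\le C\eps^{7/4}\Lambda e^{C\tau}\le C\eps^{1/4}e^{C\tau}.
\]
If $c=1/(8C)$, the right-hand side is at most $C\eps^{1/8}$, which is less than $\frac12$ for small $\eps$. Hence \eqref{boot} is strictly improved. Its left-hand side is continuous in time, and Lemma \ref{local} extends the solution by a fixed time step as long as $|U|_{31}\le L$. Therefore the solution exists and satisfies \eqref{small} on the whole interval \eqref{times}.

The bound \eqref{result} follows from \eqref{small}, \eqref{sob}, and $|\zeta_a-A|_k\lesssim\eps^2$. The proof of Theorem \ref{thm1} is complete. \qed

\begin{remark}
The initial data were used only through \eqref{init} with $s\le2n+1$. They can therefore be changed by any element of $\Cb^2$ which is $\mathcal{O}(\eps^\nu)$ in the norms $\|\cdot\|_{2n+1,w}$, $w\in\Wt_\eps$.
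\end{remark}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

\subsection{Step 1. Bounds for web solitons}
After division by $\Theta$, the terms in \eqref{web} define a probability distribution on the finite set of indices $I$. Derivatives of $\log\Theta$ are joint cumulants of the three bounded random variables
\[
J:=\sum_{i\in I}k_i,\qquad\sum_{i\in I}k_i^2,\qquad-\frac23\sum_{i\in I}k_i^3 .
\]
Hence $X$ and all its derivatives are bounded for $(\xi,y,\tau)\in\R^3$.

For $|\beta|\ge1$, the function $\frac34\partial^\beta_{\xi,y,\tau}X$ is a cumulant of order at least two with $J$ among its arguments. It does not change if this argument is replaced by $J-\mathbb{E}J$. By expanding the cumulant in moments, we obtain
\[
|\partial_{\xi,y,\tau}^\beta X|^2\lesssim(\mathbb{E}|J-\mathbb{E}J|)^2\le\operatorname{Var}J=\tfrac34\partial_\xi X .
\]
Since $X$ is bounded, integration in $\xi$ gives \eqref{crest}. This proves part (a).

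\subsection{Step 2. Reflection patterns}
We use the solutions of O-type and of $(3142)$-type, which were identified with the patterns of Miles in \cite{CK,Kodama}. Let
\[
p=\tfrac{\sqrt3}{2}(1+\kappa),\qquad q=\tfrac{\sqrt3}{2}|1-\kappa|,\qquad p^2-q^2=3\kappa,
\]
and let $\sigma=1$ if $\kappa<1$ and $\sigma=0$ if $\kappa>1$. In \eqref{web}, we take the wave numbers $(-p,-q,q,p)$ and the matrix
\[
\begin{pmatrix}1&\sqrt{p/q}&0&-2\sigma/(p-q)\\0&0&1&\sqrt{q/p}\end{pmatrix},
\]
whose maximal minors are nonnegative. Up to a factor independent of $\xi$,
\begin{equation}\label{theta}
\Theta=(p+q)\cosh(\theta_p-\theta_q)+2\sqrt{pq}\cosh(3\kappa y)+\sigma e^{\theta_p+\theta_q},
\end{equation}
where $\theta_p=p\xi-\frac23p^3\tau$ and $\theta_q=q\xi-\frac23q^3\tau$.

This function is even in $y$. By uniqueness, so is the solution given by part (a). Its normal velocity vanishes on the plane $y=0$, hence it solves the problem with a wall. After decreasing $c$, the bound \eqref{result} with $\nu=\frac32$ gives $|\zeta-A|\le C\eps$. It remains to study $A$.

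A balance of two exponentials in \eqref{theta} whose slopes in $\xi$ differ by $d$ produces a line soliton of height $d^2/3$. As $y\to+\infty$, the term with $e^{3\kappa y}$ dominates on an interval of $\xi$, and each end of this interval carries one soliton. At the left end, $d=p-q$ and the height is $\min\{\kappa^2,1\}$. At the right end, $d=p+q$ if $\kappa<1$ and $d=p-q$ if $\kappa>1$. In both cases $d=\sqrt3$, so the height is $1$ and the crest is parallel to $\xi=\sqrt3\kappa y$.

\subsection{Step 3. Run-up at the wall}
Let $\kappa>1$ and $\mu:=2\sqrt{pq}/(p+q)=\sqrt{1-\kappa^{-2}}<1$. Then
\[
A|_{y=0}=4\,\frac{1+\mu\cosh(\theta_p-\theta_q)}{(\mu+\cosh(\theta_p-\theta_q))^2}.
\]
This is a decreasing function of $\cosh(\theta_p-\theta_q)$. Its maximum is $4/(1+\mu)=\alpha(\kappa)$, which proves \eqref{runup}.

Let $\kappa<1$. We have $y_*=\frac23q\tau$ and $\theta_q=(q/p)\theta_p+3\kappa y_*$. Therefore
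\[
e^{-\theta_q}\Theta=\tfrac{\sqrt3}{2}e^{-\theta_p}+e^{\theta_p}+\tfrac{\sqrt3}{2}e^{(1-2q/p)\theta_p-6\kappa y_*}+2\sqrt{pq}\cosh(3\kappa y)\,e^{-(q/p)\theta_p-3\kappa y_*}.
\]
Let $\Theta_0$ be the sum of the first two terms, and write $e^{-\theta_q}\Theta=\Theta_0(1+\varrho)$ with $\varrho\ge0$. Since $0<q<p$, the function $\varrho$ and its $\xi$-derivatives are $\mathcal{O}(e^{-3\kappa(y_*-y)})$ for $0\le y\le y_*$, uniformly in $\xi$. Consequently,
\[
A=\tfrac43p^2\sech^2\big(\theta_p-\tfrac12\log\tfrac{\sqrt3}{2}\big)+\mathcal{O}\big(e^{-3\kappa(y_*-y)}\big).
\]
Since $\frac43p^2=(1+\kappa)^2$, this proves \eqref{stem}. Setting $y=0$ gives \eqref{runup} with $b=\sqrt3\kappa(1-\kappa)$. The proof of Theorem \ref{thm2} is complete. \qed

\section{Conclusion}\label{sec5}

The KP-II equation has been shown to describe water waves of infinite energy, uniformly in space and on its natural time scale. The result covers all web solitons and the nonsingular finite-gap solutions. In particular, the laws of Miles for the run-up and for the growth of the Mach stem hold for exact solutions of the Euler equations in the limit of small amplitude.

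Three questions remain open. First, we do not claim that the exponents $\nu=\frac12$ and $\nu=\frac32$ are optimal. The residual suggests $\nu=2$, and the energy method ignores the dispersion of errors created far away. Second, it is not known to us whether the pattern \eqref{theta} attracts the solution of the KP-II equation which starts from an incident wave alone. Theorem \ref{thm1} would transfer such a result to water waves, provided the potential has bounded derivatives. Third, times much longer than \eqref{times} seem to require a stability theory for networks of crests. For a single crest, such results are available for the KP-II equation \cite{Miz} and, at the linear level, for two-dimensional FPU lattices \cite{Yamazaki}.

\end{document}
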